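\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[top=1in, bottom=1in, left=1.25in, right=1.25in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\usepackage{mathpazo}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\fA}{\mathsf{A}}
\newcommand{\fB}{\mathsf{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\act}{act}

\title{Optimal explicit SoS lower bounds for 3XOR}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $\eps>0$ we construct, in deterministic polynomial time, 3XOR instances on $n$ variables in which no assignment satisfies more than a $1/2+\eps$ fraction of the equations, although $\Omega_\eps(n)$ levels of the Sum-of-Squares hierarchy report value~$1$. The completeness, the soundness and the linear number of levels all match those of random instances. Earlier explicit instances for linearly many levels had soundness $1-\mu$ for a small constant $\mu$, and the known ways of amplifying that gap do not keep the number of levels linear.

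Our construction places the square complex of a quantum LDPC code and the Kaufman--Oppenheim high-dimensional expander on the same group. The low-soundness direct product test on the latter can then amplify the gap with only a constant-factor increase in size.
\end{abstract}

\section{Introduction}

Random 3XOR instances are as hard for the Sum-of-Squares (SoS) hierarchy as any instances can be. They are barely more than half satisfiable, and yet linearly many levels of the hierarchy see them as fully satisfiable~\cite{Gri01,Sch08}. Dinur, Filmus, Harsha and Tulsiani~\cite{DFHT21} began the search for \emph{explicit} gap instances, and obtained a gap of $1$ vs.\ $1-\mu$ for $O(\sqrt{\log n})$ levels. Hopkins and Lin~\cite{HL22} raised the number of levels to $\Omega(n)$, again for a small constant $\mu$. We obtain the optimal gap for linearly many levels.

\begin{theorem}\label{thm:main}
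For every $\eps>0$ there are a constant $c>0$ and a deterministic polynomial-time algorithm which, given a sufficiently large $n$ in unary, outputs a 3XOR instance on $n$ variables satisfying the following:
\begin{itemize}
\item Every assignment satisfies at most a $1/2+\eps$ fraction of the equations.
\item The relaxation given by $\lfloor cn\rfloor$ levels of the SoS hierarchy has value $1$.
\end{itemize}
The equations are unweighted and involve distinct triples of variables, and each variable occurs in $O_\eps(1)$ of them.
\end{theorem}

Only the dependence of the constants on $\eps$ can be improved, since a random assignment satisfies half of the equations and $n$ levels solve the problem exactly. The theorem also gives the optimal gap for 3SAT. Replace each equation by the four clauses that exclude its violating assignments. This changes both the true value and the SoS value by the map $v\mapsto(3+v)/4$, so we get explicit formulas with a gap of $1$ vs.\ $7/8+\eps$ for $\Omega_\eps(n)$ levels.

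\paragraph{Gap amplification inside a group.}
The usual way to reach soundness $1/2+\eps$ is to build a two-prover game of small value and then to encode the answers of the provers. The encoding step costs only a constant factor. Moreover, when the constraints of the game are affine, the Hadamard code can replace the long code, and no noise has to be added~\cite{KhP06}. The difficulty is to get a game of small value and \emph{linear} size.

High-dimensional expanders provide linear-size direct product tests with small soundness~\cite{BLM24,DDL24,OS25}. Such a test amplifies the gap of a constraint system, provided that the constraints lie along the edges of the complex~\cite{IKW12,DM11,BMV25}. A general system must first be routed through the complex, along paths of logarithmic length, and this is where linear size is lost. We avoid routing by building the hard system on the symmetry group $G$ of the complex.

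The system lives on a square complex with two kinds of edges, $g\sim ga$ and $g\sim bg$, where $a$ and $b$ range over two expanding families $\fA$ and $\fB$ in $G$. The vertices of the Kaufman--Oppenheim complex $X$ are cosets $gK$ of small subgroups. For a suitable $\fA$, edges of the first kind are therefore edges of $X$. Edges of the second kind are not, but $g\mapsto bg$ is an automorphism of $X$. So we give the first prover a face $\sigma$ and ask about all of its translates $b\sigma$, and we give the second prover a small subset of one translate. Two obstacles remain.
\begin{description}
\item[The gap must not depend on the degree.] The direct product test recovers a global assignment only up to some error, and the degree of $X$ grows as this error shrinks. The known distance bounds for codes on square complexes decay with the degree, so they do not suffice. We show that every light cocycle is equivalent to one that uses few of the generators, and we choose a right-hand side that is equivalent to no such cocycle. The resulting gap is an absolute constant (Theorem~\ref{thm:base}).
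\item[The provers may succeed on only a few translates.] They can give up on all but a small fraction of the elements $b\in\fB$. However, $G$ is quasirandom, and so every dense subfamily of $\fB$ is still an excellent expander. There are only constantly many subfamilies, and we include an independent hard system for each dense one.
\end{description}

\paragraph{Relation to previous explicit constructions.}
The idea of taking a non-trivial cocycle as the right-hand side, and of deriving the SoS bound from an isoperimetric inequality, is due to~\cite{DFHT21}. Hopkins and Lin~\cite{HL22} applied it to good quantum LDPC codes~\cite{PK22,LZ22}, and Golowich and Kaufman~\cite{GK24} made the resulting instances strongly explicit. All of these instances have soundness $1-\mu$.

Both~\cite{DFHT21} and~\cite{HL22} point out that reductions within the hierarchy~\cite{Tul09} amplify the gap to $1-\eps$ vs.\ $1/2+\eps$. The standard route is parallel repetition~\cite{Raz98} followed by H\aa stad's test~\cite{Has01}. It raises the number of variables to a power depending on $\eps$, so in terms of the final size $n$ it gives $n^{\Omega_\eps(1)}$ levels. Even the low-soundness PCPs of Bafna, Minzer and Vyas~\cite{BMV25} have a polylogarithmic overhead. To our knowledge, no explicit 3XOR instances with soundness near $1/2$ were known for $\Omega(n)$ levels, even with imperfect completeness. The first two open directions in~\cite{DFHT21} ask for soundness $1/2+\eps$ with perfect completeness, and for linearly many levels. Theorem~\ref{thm:main} achieves both at once, though not by the suggested route of a simplicial complex with cosystole near $1/2$.

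We use two substantial results as black boxes: the product expansion of random codes~\cite{KP22,DHLV23}, and the direct product theorem of O'Donnell and Singer~\cite{OS25}. The square complex is the left-right Cayley complex of~\cite{DELLM22}, with local codes placed as in Dinur, Hsieh, Lin and Vidick~\cite{DHLV23}, and Section~\ref{sec:local} adapts their analysis. What is new here is the degree-independent gap and the amplification without routing.

\paragraph{Open directions.}
\begin{description}
\item[Strong explicitness] We find the right-hand side by linear algebra, as do~\cite{DFHT21,HL22}, so our instances do not have the strong explicitness of~\cite{GK24}. Can both be achieved together?
\item[Dependence on $\eps$] Our constant $c$ decays extremely fast with $\eps$, whereas random instances give $c=\eps^{O(1)}$. Can explicit instances match this?
\item[Other predicates] Are there optimal explicit gaps, for linearly many levels, for all predicates that contain a pairwise independent subgroup? The direct sum used in Chan's reduction~\cite{Cha16} increases the size polynomially.
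\end{description}

\section{Preliminaries}

\subsection{The Sum-of-Squares hierarchy}

We use the formulation of~\cite{DFHT21}. A solution to the level-$t$ relaxation of a 3XOR instance is a collection of unit vectors $\mathbf u_S$, one for each set $S$ of at most $t$ variables, such that $\ip{\mathbf u_S,\mathbf u_{S'}}$ depends only on the symmetric difference of $S$ and $S'$. Its value is the average of $\frac12\bigl(1+(-1)^b\ip{\mathbf u_T,\mathbf u_\emptyset}\bigr)$ over the equations $\sum_{i\in T}x_i=b$.

A \emph{derivation} from a linear system over $\F_2$ is a sequence of equations, each of which belongs to the system or is the sum of two earlier ones. Its \emph{width} is the largest number of variables in any of its equations. A \emph{refutation} is a derivation of $0=1$.

\begin{lemma}[{\cite{Gri01,Sch08}; see \cite[Lemma 2.1]{DFHT21}}]\label{lem:sos}
Let $t\ge3$. If a 3XOR instance has no refutation of width at most $2t$, then its level-$t$ relaxation has value $1$.
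\end{lemma}

Width behaves well under disjoint unions and local substitutions.

\begin{lemma}\label{lem:width}
\begin{enumerate}
\item[(a)] If a union of systems on disjoint sets of variables has a refutation of width at most $w$, then so does one of the systems.
\item[(b)] Let $\Phi,\Psi$ be systems. Suppose that each variable of $\Psi$ is replaced by an affine form in at most $K$ variables of $\Phi$, and that this turns each equation of $\Psi$ into $0=0$ or into an equation derivable from $\Phi$ in width at most $K$. If $\Psi$ has a refutation of width $w\ge1$, then $\Phi$ has one of width at most $Kw$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), split each line of the refutation into the contributions of the separate systems. In the last line every contribution is $0=0$ or $0=1$, and at least one is $0=1$. The contributions of that system form a refutation. For (b), substitute into every line, and insert the derivations of the substituted axioms.
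\end{proof}

\subsection{Expanding families}

Let $G$ be a finite group. A family $\fA=(a_i)$ of elements of $G$, with repetitions allowed, is a \emph{$\lambda$-expander} if $\norm{\E_i\rho(a_i)}\le\lambda$ for every non-trivial irreducible unitary representation $\rho$. This property is preserved if all the elements are multiplied by a fixed element, or are repeated the same number of times. It implies the mixing inequality
\begin{equation}\label{eq:mixing}
\E_i\sum_{g\in G}f(g)f'(ga_i)\le\frac{\norm f_1\norm{f'}_1}{|G|}+\lambda\norm f_2\norm{f'}_2
\end{equation}
for all $f,f'\colon G\to\mathbb R_{\ge0}$, as well as the same inequality with $a_ig$ in place of $ga_i$.

The next lemma uses a tensor-square argument that is familiar from the study of quasirandom groups~\cite{Gow08,BT14}.

\begin{lemma}\label{lem:dense}
Suppose that all non-trivial irreducible representations of $G$ have dimension at least $D$. If $(b_j)_{j\in[T]}$ is a $\lambda$-expander and $J\subseteq[T]$ has size at least $\zeta T$, then $(b_j)_{j\in J}$ is a $\sqrt{(\lambda+1/D)/\zeta}$-expander.
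\end{lemma}
\begin{proof}
Let $\rho$ be non-trivial and irreducible, and let $u,v$ be unit vectors. Then
\[
\Bigl|\E_{j\in J}\ip{\rho(b_j)u,v}\Bigr|^2\le\frac1\zeta\E_{j\in[T]}|\ip{\rho(b_j)u,v}|^2
=\frac1\zeta\Bigl\langle\E_{j\in[T]}(\rho\otimes\bar\rho)(b_j)\,u\otimes\bar u,\ v\otimes\bar v\Bigr\rangle .
\]
The invariant part of $\rho\otimes\bar\rho$ contributes $\E_{g\in G}|\ip{\rho(g)u,v}|^2=1/\dim\rho$ to the last inner product, by Schur orthogonality. Its orthogonal complement contributes at most $\lambda$.
\end{proof}

\subsection{Product expansion}

Let $\C_A,\C_B\subseteq\F_2^\Delta$ be linear codes. The tensor code $\C_A\otimes\C_B$ consists of the $\Delta\times\Delta$ matrices with columns in $\C_A$ and rows in $\C_B$. Call $M=R+R'$ a \emph{decomposition} of a matrix $M$ if the rows of $R$ lie in $\C_B$ and the columns of $R'$ lie in $\C_A$. Its \emph{cost} is the number of non-zero rows of $R$ plus the number of non-zero columns of $R'$. The pair $(\C_A,\C_B)$ is \emph{$\kappa$-product-expanding} if every matrix $M$ that has a decomposition has one of cost at most $|M|/(\kappa\Delta)$, where $|M|$ is the number of non-zero entries. Taking $M$ to be a single row or column shows that both codes then have distance at least $\kappa\Delta$.

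\begin{theorem}[{Kalachev and Panteleev~\cite[Theorem 1]{KP22}; also \cite{DHLV23}}]\label{thm:codes}
There are absolute constants $\kappa\in(0,1]$ and $\Delta_0\in\mathbb N$ with the following property. For every $\Delta\ge\Delta_0$ divisible by $4$, there are codes $\C_A,\C_B\subseteq\F_2^\Delta$ of dimensions $\Delta/4$ and $3\Delta/4$ such that both $(\C_A,\C_B)$ and $(\C_A^\perp,\C_B^\perp)$ are $\kappa$-product-expanding.
\end{theorem}

The cited theorem says that a random pair of codes, with rates bounded away from $1$, is product-expanding with probability tending to $1$. The statement above follows by applying it to a random pair and to its dual pair. We fix this $\kappa$ for the rest of the paper.

\subsection{The Kaufman--Oppenheim complexes}

We use the variant of the complexes of~\cite{KO23,KOW25} that is analyzed in~\cite{OS25}. Let $d\ge4$, let $p$ be a prime, let $r>3d$, and let $q=p^r$. Write $\F_q$ as the quotient of $\F_p[\xi]$ by an irreducible polynomial of degree $r$. Let $G=\SL_d(\F_q)$, with rows and columns indexed by $\Z_d$, and let $e_{i,j}(\cdot)$ denote the elementary matrices. For $a\in\Z_d$ put
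\[
H_a:=\{e_{a-1,a}(f): f\in\F_p[\xi],\ \deg f\le3\},\qquad K_a:=\ip{H_{a'}:a'\ne a}.
\]
The subgroups $H_a$ generate $G$, and $|K_a|$ is bounded in terms of $d$ and $p$ alone. The vertices of the complex $X$ are the pairs $(a,gK_a)$, and $a$ is the \emph{type} of such a vertex. The faces are the sets
\[
[g]_I:=\{(a,gK_a):a\in I\},\qquad g\in G,\ I\subseteq\Z_d .
\]
An \emph{$m$-set} is a face with $m$ vertices. A \emph{random} $m$-set is $[g]_I$ for a uniform $g$ and a uniform $I$ of size $m$. The group $G$ acts on $X$ by left multiplication, and this action preserves types and the distribution of random $m$-sets.

\paragraph{Spectral expansion}
From now on $\lambda:=4d^2/\sqrt p$. The next lemma is a form of the spectral bound of Kaufman and Oppenheim~\cite{KO23}. A proof for the present variant is given in Appendix~\ref{app:spectral}.

\begin{lemma}\label{lem:spectral}
Let $I,I'\subseteq\Z_d$ be disjoint. Consider a finite-dimensional unitary representation of $G$ without non-zero invariant vectors. If $u$ is fixed by $H_a$ for all $a\notin I$, and $u'$ is fixed by $H_a$ for all $a\notin I'$, then $|\ip{u,u'}|\le\lambda\norm u\norm{u'}$.
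\end{lemma}

For distinct $a,a'\in\Z_d$, let $\fA_{a,a'}$ be the family $(hh')_{h\in K_a,\,h'\in K_{a'}}$. The average of a representation over this family is the product of the projections onto the $K_a$-fixed and the $K_{a'}$-fixed vectors. Hence $\fA_{a,a'}$ is a $\lambda$-expander.

Every non-trivial irreducible representation of $G$ has dimension at least $q-1$. Indeed, it is non-trivial on the subgroup $e_{0,1}(\F_q)$, whose conjugates generate $G$. Some non-trivial character of this subgroup therefore occurs in it, and conjugation by diagonal matrices shows that all $q-1$ of them occur.

\paragraph{Sampling}
Let $W$ be a set of vertices of $X$, or a set of ordered pairs of distinct vertices. For an $m$-set $\sigma$ with $m\ge2$, let $W(\sigma)$ be the fraction of its vertices, respectively of its ordered pairs of distinct vertices, that lie in $W$. The mean $\wt(W):=\E_\sigma W(\sigma)$ does not depend on $m$.

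\begin{lemma}\label{lem:sampling}
For a random $m$-set $\sigma$, the variance of $W(\sigma)$ is at most $8/m+\lambda$.
\end{lemma}
\begin{proof}
Let $t$ range over types, respectively over ordered pairs of distinct types. Let $w_t(g)$ indicate whether the vertex or pair of type $t$ in $[g]_{\Z_d}$ lies in $W$, and let $\bar w_t$ be its mean over $g$. The function $w_t$ is invariant under right multiplication by $H_a$ for $a\notin t$. For disjoint $t,t'$, Lemma~\ref{lem:spectral}, applied to the functions on $G$ of mean zero, gives $\E_g w_t(g)w_{t'}(g)\le\bar w_t\bar w_{t'}+\lambda$.

Now $\E W(\sigma)^2=\E w_t(g)w_{t'}(g)$, where $\sigma=[g]_I$ and $t,t'$ are drawn independently from $I$. They intersect with probability at most $4/m$. Otherwise they form a uniform disjoint pair in $\Z_d$, whose distribution is within total variation distance $4/d$ of that of an independent pair. Hence $\E W(\sigma)^2\le4/m+\wt(W)^2+4/d+\lambda$.
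\end{proof}

\paragraph{Direct product testing}
A \emph{table} $F$ on $k$-sets assigns to each $k$-set $\sigma$ a function $F(\sigma)$ from $\sigma$ to an alphabet $\Sigma$. For a function $f$ on the vertices of $X$, we write $F(\sigma)\approx_\eta f$ if the two functions differ on at most an $\eta$ fraction of $\sigma$. Let $k=\ell^2$. The \emph{V-test} picks a uniform $g\in G$ and a uniform pair $I,I'\subseteq\Z_d$ with $|I|=|I'|=k$ and $|I\cap I'|=\ell$. It accepts if $F([g]_I)$ and $F([g]_{I'})$ agree on $[g]_{I\cap I'}$.

\begin{theorem}[{O'Donnell and Singer~\cite[Theorem 1.1]{OS25}}]\label{thm:dp}
For all $\theta,\eta>0$ there is $\theta'\in(0,1]$ such that the following holds whenever $k$ is a sufficiently large square, $d$ is sufficiently large in terms of $k$, the prime $p$ is sufficiently large in terms of $d$, and $r>3d$. If a table $F$ on $k$-sets, over any finite alphabet $\Sigma$, passes the V-test with probability at least $\theta$, then there is a function $f$ from the vertices of $X$ to $\Sigma$ such that
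\[
\Pr_\sigma[F(\sigma)\approx_\eta f]\ge\theta'.
\]
\end{theorem}

The theorem is stated in~\cite{OS25} with $\eta=\exp(-\theta^{-\Omega(1)})$ and $\theta'=\theta^{O(1)}$, and decreasing $\theta$ gives the form above. It builds on~\cite{BM24,DD24,BLM24,DDL24,KOW25}. None of its parameters depends on $\Sigma$; on this point see also~\cite[Appendix A]{BMV25}.

\section{Main result}

We first construct, on any group with two expanding families, a hard linear system whose gap is an absolute constant (Sections~\ref{sec:local} and~\ref{sec:base}). We then combine such systems into a game of small value on $X$ (Section~\ref{sec:game}), and convert the game into a 3XOR instance (Section~\ref{sec:xor}). Three absolute constants are used throughout:
\[
\lambda_0:=\kappa^2/512,\qquad\mu_0:=\kappa^2\lambda_0/16,\qquad\mu:=\mu_0/4 .
\]

\subsection{Local geometry of square complexes}\label{sec:local}

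Let $G$ be any group of order $N$, and let $\fA=(a_i)_{i\in[\Delta]}$ and $\fB=(b_j)_{j\in[\Delta]}$ be $\lambda_0$-expanders in $G$. The square complex has vertex set $G\times\{00,10,01,11\}$, which we view as four \emph{layers}. For $g\in G$, $*\in\{0,1\}$ and $i,j\in[\Delta]$ it has
\begin{itemize}
\item an $\fA$-edge with label $i$, joining $(g,0{*})$ and $(ga_i,1{*})$;
\item a $\fB$-edge with label $j$, joining $(g,{*}0)$ and $(b_jg,{*}1)$;
\item a square with label $(i,j)$ and corners $(g,00)$, $(ga_i,10)$, $(b_jg,01)$, $(b_jga_i,11)$.
\end{itemize}
Edges and squares with different labels are distinct, even if they have the same vertices. A \emph{direction} is the set of all $2N$ edges of a given kind and label, so there are $2\Delta$ directions and $4\Delta N$ edges. Each vertex $v$ lies in exactly one square of each label $(i,j)$. We view these squares as the entries of a $\Delta\times\Delta$ matrix, whose rows are the $\fA$-edges at $v$ and whose columns are the $\fB$-edges at $v$.

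Let $(\C_A,\C_B)$ be a $\kappa$-product-expanding pair. Put $\C_e:=\C_B$ for an $\fA$-edge $e$, and $\C_e:=\C_A$ for a $\fB$-edge $e$. A $0$-cochain $x\in C^0$ assigns to each vertex $v$ a word $x_v\in\C_A\otimes\C_B$, viewed as a function on the squares containing $v$. A $1$-cochain $z\in C^1$ assigns to each edge $e$ a word $z_e\in\C_e$, viewed as a function on the squares containing $e$. Finally, $C^2$ is the space of $\F_2$-valued functions on squares. The coboundary maps are
\[
(\delta x)_e:=x_u|_e+x_v|_e\quad(e=uv),\qquad(\delta z)(s):=\sum_{e\subset s}z_e(s),
\]
and $\delta\delta=0$. We write $B^1:=\delta C^0$ and $Z^1:=\{z\in C^1:\delta z=0\}$. The weight $|z|$ is the number of \emph{edges} with $z_e\ne0$, and $|\delta z|$ is the number of squares with $\delta z(s)=1$. We call $z$ \emph{minimal} if it has the least weight in $z+B^1$.

Given $z$, call a direction \emph{heavy} if $z$ is non-zero on at least $\lambda_0N$ of its edges, and \emph{light} otherwise. An edge or a square is light if all of its directions are. The first proposition says that, outside a few heavy directions, a small minimal cochain has a large coboundary.

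\begin{proposition}\label{prop:light}
Let $z\in C^1$ be minimal, with $|z|\le\mu_0\Delta N$. Then at most $\kappa^2\Delta/16$ directions are heavy, and the set $S$ of light edges on which $z$ is non-zero satisfies $|\delta z|\ge\lambda_0\Delta|S|$.
\end{proposition}
\begin{proof}
The number of heavy directions is at most $|z|/(\lambda_0N)\le\kappa^2\Delta/16$. Suppose, for contradiction, that $|\delta z|<\lambda_0\Delta|S|$. Let $\deg(v)$ be the number of edges of $S$ at $v$, and let $U:=\{v:\deg(v)\ge\kappa\Delta/8\}$.

\emph{Step 1: at least half of the edges of $S$ touch $U$.} Let $S'$ be the set of edges of $S$ with no endpoint in $U$, and let $e\in S'$. The word $z_e$ is non-zero on at least $\kappa\Delta$ squares. At most $\kappa\Delta/4$ of these are not light, and at most $\kappa\Delta/4$ contain another edge of $S$ that shares an endpoint with $e$. In each of the remaining squares $s$, either $\delta z(s)=1$ or the edge opposite to $e$ lies in $S$.

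Fix a direction. Its edges form two copies of $G$, one for each value of $*$. Let $S_0,S_1\subseteq G$ be the parts of $S$ in these copies. Both have size below $\lambda_0N$. By~\eqref{eq:mixing}, the number of squares that have two edges of this direction in $S$ is at most
\[
\Delta\Bigl(\frac{|S_0||S_1|}N+\lambda_0\sqrt{|S_0||S_1|}\Bigr)\le\lambda_0\Delta\bigl(|S_0|+|S_1|\bigr).
\]
Summing over directions, we get
\[
\tfrac12\kappa\Delta|S'|\le4|\delta z|+2\lambda_0\Delta|S|\le6\lambda_0\Delta|S| ,
\]
and so $|S'|\le|S|/2$. Each vertex has $2\Delta$ edges, hence
\begin{equation}\label{eq:SU}
0<|S|\le4\Delta|U| .
\end{equation}

\emph{Step 2: the vertices of $U$ have too many edges of $S$ nearby.} Fix $v\in U$. Let $R$ be the matrix whose rows are the values of $z$ on the $\fA$-edges at $v$, let $R'$ be the matrix whose columns are its values on the $\fB$-edges at $v$, and put $M:=R+R'$. Every decomposition of $M$ has the form $(R+x_v)+(R'+x_v)$ with $x_v\in\C_A\otimes\C_B$, and passing to it adds to $z$ the coboundary of a cochain supported on $v$. As $z$ is minimal, every decomposition has cost at least $\deg(v)$. Product expansion gives
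\[
|M|\ge\kappa\Delta\deg(v)\ge\kappa^2\Delta^2/8 .
\]
The heavy rows and columns contain at most $\kappa^2\Delta^2/16$ entries, so $M$ is non-zero on at least $\kappa^2\Delta^2/16$ light squares. In each such square $s$, either $\delta z(s)=1$ or one of the two edges avoiding $v$ lies in $S$. In the second case, $s$ is determined by an edge $vw$ together with an edge of $S$ at $w$. Therefore
\begin{equation}\label{eq:paths}
\frac{\kappa^2}{16}\Delta^2|U|\le4|\delta z|+\sum_{v\in U}\ \sum_{\text{edges }vw}\deg(w).
\end{equation}
By~\eqref{eq:SU}, the first term on the right is less than $16\lambda_0\Delta^2|U|$. Also $\norm{\deg}_1=2|S|\le2\mu_0\Delta N$ and $\norm{\deg}_2^2\le2\Delta\cdot2|S|\le16\Delta^2|U|$. Each layer is adjacent to two others. Applying~\eqref{eq:mixing} to each ordered pair of adjacent layers, and then Cauchy--Schwarz, bounds the second term by
\[
\Delta\Bigl(\frac{|U|\,\norm{\deg}_1}N+2\lambda_0\sqrt{|U|}\,\norm{\deg}_2\Bigr)\le(2\mu_0+8\lambda_0)\Delta^2|U| .
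\]
So~\eqref{eq:paths} gives $\kappa^2/16\le26\lambda_0$, whereas $\kappa^2/16=32\lambda_0$.
\end{proof}

We also need an isoperimetric inequality for the dual objects. A \emph{chain} $y$ assigns to each edge $e$ an arbitrary $\F_2$-valued function $y_e$ on the squares containing $e$. For a vertex $v$, let $Y_v:=\sum_{e\ni v}y_e$, viewed as a $\Delta\times\Delta$ matrix. Call $v$ \emph{active} if $Y_v\notin(\C_A\otimes\C_B)^\perp$, and let $\act(y)$ be the number of active vertices. The distance of $y$ from the trivial chains is
\[
\varphi(y):=\min_{w\in C^2}\ \bigl|\{e:y_e+w|_e\notin\C_e^\perp\}\bigr| .
\]
The next proposition follows the passage from coboundary expansion to boundary expansion in~\cite{DHLV23}. Put $N_0:=\mu_0N/(8\Delta)$.

\begin{proposition}\label{prop:iso}
Suppose that $(\C_A^\perp,\C_B^\perp)$ is also $\kappa$-product-expanding. If $\varphi(y)\le N_0$, then $\act(y)\ge\lambda_0\varphi(y)/(8\Delta^2)$.
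\end{proposition}
\begin{proof}
Neither $\varphi$ nor the set of active vertices changes if we add $w|_e$ to every $y_e$, or add a word of $\C_e^\perp$ to some $y_e$. So we may assume that $y$ is non-zero on exactly $\varphi(y)$ edges.

Let $v$ be inactive, and write $Y_v=R+R'$, where $R$ collects the $\fA$-edges and $R'$ the $\fB$-edges. As $Y_v\in(\C_A\otimes\C_B)^\perp$, we also have $Y_v=\tilde R+\tilde R'$, with the rows of $\tilde R$ in $\C_B^\perp$ and the columns of $\tilde R'$ in $\C_A^\perp$. The matrix $w_v:=R+\tilde R=R'+\tilde R'$ satisfies
\begin{equation}\label{eq:guess}
w_v|_e+y_e\in\C_e^\perp\qquad\text{for all }e\ni v .
\end{equation}
If $y$ vanishes on all edges at $v$, we take $w_v=0$. For an edge $e=uv$ with both endpoints inactive, put $z_e:=w_u|_e+w_v|_e$, and put $z_e:=0$ for all other edges. By~\eqref{eq:guess}, $z$ is a $1$-cochain for the pair $(\C_A^\perp,\C_B^\perp)$. Moreover $|z|\le4\Delta\varphi(y)\le\mu_0N/2$, and $\delta z$ vanishes on every square with no active corner.

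Let $z'=z+\delta x$ be minimal, where $x_v\in\C_A^\perp\otimes\C_B^\perp$. Since $|z'|<\lambda_0N$, no direction is heavy for $z'$, and Proposition~\ref{prop:light} gives
\[
|z'|\le\frac{|\delta z|}{\lambda_0\Delta}\le\frac{\Delta\act(y)}{\lambda_0}.
\]
Call a square \emph{bad} if it has an active corner, or an edge on which $z'$ is non-zero. There are at most $2\Delta^2\act(y)/\lambda_0$ bad squares. The matrices $w_v+x_v$ still satisfy~\eqref{eq:guess}, and on a square $s$ that is not bad, those of its four corners all take the same value. Let $w(s)$ be this value, and set $w(s):=0$ on bad squares. Then $y_e+w|_e\in\C_e^\perp$ for each edge $e$ that lies in no bad square. Hence $\varphi(y)\le8\Delta^2\act(y)/\lambda_0$.
\end{proof}

\subsection{A gap that is independent of the degree}\label{sec:base}

Let $\fA$ and $\fB$ now be $\lambda_0$-expanders of arbitrary sizes. By repeating their elements, we bring both to the size $\Delta:=4\Delta_0|\fA||\fB|$. We take $(\C_A,\C_B)$ from Theorem~\ref{thm:codes}, and find it by exhaustive search. For $\beta\in C^1$, consider the linear system $\delta x=\beta$. Its variables are the coordinates of the words $x_v$ in a fixed basis of $\C_A\otimes\C_B$. Each edge $e=uv$ carries $\Delta$ equations,
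\[
x_u(s)+x_v(s)=\beta_e(s)\qquad(s\supset e),
\]
and an assignment \emph{violates} $e$ if it falsifies at least one of them.

\begin{theorem}\label{thm:base}
For fixed $\Delta$ and sufficiently large $N$, one can find in time polynomial in $N$ a cochain $\beta$ for which the system $\Phi(\fA,\fB)$ given by $\delta x=\beta$ satisfies the following:
\begin{itemize}
\item Every assignment violates more than a $\mu$ fraction of the edges.
\item Every refutation has width at least $\lambda_0N_0/(16\Delta^2)=\Omega_\Delta(N)$.
\end{itemize}
\end{theorem}

What matters for the sequel is that $\mu$ does not depend on $\Delta$.

\begin{proof}
\emph{Construction.} The spaces $C^0,C^1,C^2$ have dimensions $\frac34\Delta^2N$, $2\Delta^2N$ and $\Delta^2N$. Hence $\dim Z^1-\dim B^1\ge\Delta^2N/4$. For a set $\mathcal D$ of at most $\kappa^2\Delta/16$ directions, let $C^1_{\mathcal D}$ be the space of $1$-cochains supported on $\mathcal D$. Its dimension is at most $2\Delta N|\mathcal D|\le\Delta^2N/8$. So the subspace $Z^1\cap(B^1+C^1_{\mathcal D})$ has codimension at least $\Delta^2N/8>2\Delta$ in $Z^1$.

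There are at most $2^{2\Delta}$ sets $\mathcal D$, so the expected number of these subspaces that contain a uniform element of $Z^1$ is less than $1$. We find a $\beta\in Z^1$ outside all of them by the method of conditional expectations, as in~\cite{APY09}. That is, we fix the coordinates of $\beta$ in a basis of $Z^1$ one at a time, and compute each conditional probability by Gaussian elimination.

\emph{Soundness.} An assignment $x$ violates exactly $|\beta+\delta x|$ edges. Let $z$ be a minimal element of $\beta+B^1$, and suppose that $|z|\le\mu\cdot4\Delta N=\mu_0\Delta N$. Since $\delta z=0$, Proposition~\ref{prop:light} shows that $z$ is supported on its heavy directions, and that there are at most $\kappa^2\Delta/16$ of them. This contradicts the choice of $\beta$.

\emph{Completeness.} We use the argument of Ben-Sasson and Wigderson~\cite{BW01}, in the form given in~\cite{DFHT21,HL22}. Attach a chain to each line of a refutation. An axiom gets the indicator of its pair $(e,s)$, and a sum of two lines gets the sum of their chains. The line with chain $y$ is the equation
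\[
\sum_v\ip{Y_v,x_v}=\sum_e\ip{y_e,\beta_e},
\]
so it has at least $\act(y)$ variables. The function $\varphi$ is subadditive, and is at most $1\le N_0$ on axioms.

Let $y^*$ be the chain of the last line, $0=1$. Then $\act(y^*)=0$. If $\varphi(y^*)\le N_0$, then Proposition~\ref{prop:iso} gives $\varphi(y^*)=0$, so there is a $w\in C^2$ with $y^*_e+w|_e\in\C_e^\perp$ for all $e$. The right-hand side of the last line would then be $\sum_e\ip{w|_e,\beta_e}=\ip{w,\delta\beta}=0$. Thus $\varphi(y^*)>N_0$.

Starting from the last line, move repeatedly to the summand with the larger value of $\varphi$, and stop as soon as this value is at most $N_0$. By subadditivity we stop at a line with $N_0/2<\varphi(y)\le N_0$. By Proposition~\ref{prop:iso}, this line has at least $\lambda_0N_0/(16\Delta^2)$ variables.
\end{proof}

\subsection{A two-prover game of linear size}\label{sec:game}

We now return to $G=\SL_d(\F_q)$ and the complex $X$, with $N=|G|$. Fix a target value $\theta\in(0,1)$.

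\paragraph{Parameters.}
Let $\eta:=\mu/6$, and let $\theta'$ be given by Theorem~\ref{thm:dp} for acceptance probability $\theta^2/32$ and error $\eta$. Put
\[
\theta_1:=\theta\theta'/16,\qquad\theta_2:=\theta_1^4/2,\qquad\zeta:=\theta\theta_2/2 .
\]
Choose $k=\ell^2$, then $d$, and then $p$, so large that Theorem~\ref{thm:dp} applies and
\begin{equation}\label{eq:params}
\frac{8/\ell+\lambda}{\eta^2}<\theta_2,\qquad
\frac{k^2}{d-k}\le\frac{\theta^2}{32},\qquad
\frac2{d-1}\le\frac{\theta'}2,\qquad
\frac{\lambda+1/(p-1)}\zeta\le\lambda_0^2 .
\end{equation}
Only $r$ grows. From here on, constants in $O(\cdot)$ and $\Omega(\cdot)$ may depend on $\theta$ but not on $r$, and we assume that $r$ is large. By Lemma~\ref{lem:sampling}, Chebyshev's inequality and~\eqref{eq:params}, for $m\in\{\ell,k\}$ and a random $m$-set $\sigma$,
\begin{equation}\label{eq:sample}
\Pr_\sigma[W(\sigma)\le w]\ge\theta_2\quad\Longrightarrow\quad\wt(W)\le w+\eta .
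\end{equation}

\paragraph{Construction.}
Let $(b_j)_{j\in[T]}$ be the family $\fA_{0,1}$, so that $T=O(1)$. For $j_0\in[T]$ and $J\subseteq[T]$ with $|J|\ge\zeta T$, let
\[
\fB_{J,j_0}:=(b_jb_{j_0}^{-1})_{j\in J}.
\]
By Lemma~\ref{lem:dense} and~\eqref{eq:params}, each $\fB_{J,j_0}$ is a $\lambda_0$-expander, as is each $\fA_{a,a'}$. Let $\Phi$ be the union of the systems
\[
\Phi(\fA_{a,a'},\fB_{J,j_0})\qquad(a\ne a',\quad|J|\ge\zeta T,\quad j_0\in[T]),
\]
on disjoint sets of variables. There are $O(1)$ of these systems, each with $\Delta=O(1)$. By Theorem~\ref{thm:base} and Lemma~\ref{lem:width}(a),
\begin{equation}\label{eq:phiwidth}
\text{every refutation of $\Phi$ has width $\Omega(N)$.}
\end{equation}

We distribute the variables of $\Phi$ among the vertices of $X$. In the system indexed by $(a,a',J,j_0)$, the vertex $(g,0{*})$ and its variables are \emph{owned} by $(a,gK_a)$, and the vertex $(g,1{*})$ and its variables are owned by $(a',gK_{a'})$. Each vertex $v$ of $X$ owns $O(1)$ variables. Let $\Sigma_v$ be the set of assignments to them. An assignment to $\Phi$ is then the same thing as a function $f$ on the vertices of $X$ with $f(v)\in\Sigma_v$.

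For a $k$-set $\sigma$, let $\Gamma(\sigma):=\bigcup_{j\in[T]}b_j\sigma$. An edge of $\Phi$ is \emph{inside} $\Gamma(\sigma)$ if both of its endpoints are owned by vertices of $\Gamma(\sigma)$. Let $\Lambda_\sigma$ be the set of assignments to the variables owned by $\Gamma(\sigma)$ that violate no edge inside $\Gamma(\sigma)$. This is an affine space. It is non-empty, because otherwise $\Phi$ would have a refutation of width $O(1)$, contrary to~\eqref{eq:phiwidth}. The game is played as follows.
\begin{enumerate}
\item The verifier picks a uniform \emph{seed} $\omega=(g,I,I_0,j)$, where $g\in G$, $I_0\subset I\subseteq\Z_d$, $|I_0|=\ell$, $|I|=k$ and $j\in[T]$.
\item The first prover receives $\sigma=[g]_I$ and answers with an element of $\Lambda_\sigma$.
\item The second prover receives $\tau=b_j[g]_{I_0}$ and answers with an assignment to the variables owned by $\tau$.
\item The verifier accepts if the second answer is the restriction of the first.
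\end{enumerate}
There are $O(N)$ seeds, and each question arises from $O(1)$ of them.

\paragraph{Soundness.}
We first extract from Theorem~\ref{thm:dp} a global function that is close to the answers of both provers. In the next lemma, all values at a vertex $v$ lie in $\Sigma_v$.

\begin{lemma}\label{lem:decode}
Let $F$ be a table on $k$-sets and $P_2$ a table on $\ell$-sets. Suppose that $F(\sigma)|_\tau=P_2(\tau)$ with probability at least $\theta/2$, for a random $k$-set $\sigma$ and a uniform $\ell$-subset $\tau$ of $\sigma$. Then there is an assignment $f$ such that
\[
\Pr_\sigma[F(\sigma)\approx_\eta f]\ge\theta_1\qquad\text{and}\qquad\Pr_\tau[P_2(\tau)\approx_{2\eta}f]\ge\theta_1 .
\]
\end{lemma}
\begin{proof}
Call $\sigma$ \emph{good} if $F(\sigma)|_\tau=P_2(\tau)$ for at least a $\theta/4$ fraction of its $\ell$-subsets $\tau$. With probability at least $\theta/4$, the set $\sigma$ is good and $F(\sigma)|_\tau=P_2(\tau)$. Let $\tilde F$ equal $F$ on good sets. On every other set $\sigma=[g]_I$, let $\tilde F(\sigma)$ be the constant function whose value is a new symbol $\bot_I$.

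Pick a uniform $g$ and a uniform $I_0$ of size $\ell$, and then two independent sets $I,I'\supset I_0$ of size $k$. By Cauchy--Schwarz, with probability at least $\theta^2/16$ both $\tilde F([g]_I)$ and $\tilde F([g]_{I'})$ restrict to $P_2([g]_{I_0})$. The event $I\cap I'=I_0$ fails with probability at most $k^2/(d-k)\le\theta^2/32$, and conditioning on it gives the distribution of the V-test. So $\tilde F$ passes the V-test with probability at least $\theta^2/32$. Theorem~\ref{thm:dp} gives an $f$ with $\Pr[\tilde F(\sigma)\approx_\eta f]\ge\theta'$.

If $\sigma=[g]_I$ is not good and $\tilde F(\sigma)\approx_\eta f$, then $f(v)=\bot_I$ for at least half of the vertices $v\in\sigma$. Given a uniform vertex $v$ of a random $\sigma$, the set $I$ is uniform among $\binom{d-1}{k-1}\ge d-1$ possibilities. Hence such sets $\sigma$ have probability at most $2/(d-1)\le\theta'/2$. It follows that, with probability at least $\theta'/2\ge\theta_1$, the set $\sigma$ is good and $F(\sigma)\approx_\eta f$. This stays true if we replace each value $f(v)\notin\Sigma_v$ by an arbitrary element of $\Sigma_v$.

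Fix such a $\sigma$. By Chebyshev's inequality, $F(\sigma)|_\tau\approx_{2\eta}f$ fails for at most a $1/(4\ell\eta^2)\le\theta/8$ fraction of its $\ell$-subsets. So at least a $\theta/8$ fraction of them satisfy $P_2(\tau)\approx_{2\eta}f$. The total probability of such $\tau$ is at least $(\theta'/2)(\theta/8)=\theta_1$.
\end{proof}

\begin{proposition}\label{prop:game}
Every pair of strategies wins the game with probability less than $\theta$.
\end{proposition}
\begin{proof}
Suppose that the strategies $P_1,P_2$ win with probability at least $\theta$. We will find an assignment that violates less than a $\mu$ fraction of the edges in one of the systems that make up $\Phi$.

\emph{Step 1: decoding each translate.} Let $J_1$ be the set of $j$ for which the provers win with probability at least $\theta/2$ conditioned on $j$. Then $|J_1|\ge\theta T/2$. For $j\in J_1$, define a table by $F_j(b_j\sigma):=P_1(\sigma)|_{b_j\sigma}$. Since $b_j$ preserves the distribution of $k$-sets, Lemma~\ref{lem:decode} applies to $F_j$ and $P_2$. It gives an assignment $f_j$ for which both
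\[
\mathcal S_j:=\{\sigma:P_1(\sigma)|_{b_j\sigma}\approx_\eta f_j\}
\qquad\text{and}\qquad
\mathcal T_j:=\{\tau:P_2(\tau)\approx_{2\eta}f_j\}
\]
have probability at least $\theta_1$.

\emph{Step 2: one assignment for many translates.} Cauchy--Schwarz, applied to the product sets $\mathcal S_j\times\mathcal T_j$, gives
\[
\E_{j,j'\in J_1}\Pr[\mathcal S_j\cap\mathcal S_{j'}]\cdot\Pr[\mathcal T_j\cap\mathcal T_{j'}]\ge\theta_1^4=2\theta_2 .
\]
Hence there are $j_0\in J_1$ and $J\subseteq J_1$, with $|J|\ge\theta_2|J_1|\ge\zeta T$, such that
\[
\Pr[\mathcal S_j\cap\mathcal S_{j_0}]\ge\theta_2\quad\text{and}\quad\Pr[\mathcal T_j\cap\mathcal T_{j_0}]\ge\theta_2\qquad\text{for all }j\in J .
\]
Put $f:=f_{j_0}$. For $j\in J$, let $D_j$ be the set of vertices on which $f_j$ and $f$ differ. Every $\tau\in\mathcal T_j\cap\mathcal T_{j_0}$ has $D_j(\tau)\le4\eta$, so~\eqref{eq:sample} gives $\wt(D_j)\le5\eta$.

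\emph{Step 3: few $\fA$-edges are violated.} Let $L$ be the set of ordered pairs $(u,v)$ of distinct vertices of $X$ such that $f$ violates some edge of $\Phi$ whose endpoints are owned by $u$ and $v$. Let $\sigma\in\mathcal S_{j_0}$. The answer $P_1(\sigma)$ violates no edge inside $\Gamma(\sigma)$, so every pair of $L$ in $b_{j_0}\sigma$ contains a vertex on which $P_1(\sigma)$ and $f$ differ. Thus $L(b_{j_0}\sigma)\le2\eta$, and~\eqref{eq:sample} gives $\wt(L)\le3\eta$.

Keep $J$ and $j_0$ fixed, and choose the ordered pair $a\ne a'$ uniformly. A uniform $\fA$-edge of the system $(a,a',J,j_0)$ joins $(g,0{*})$ and $(ghh',1{*})$, for uniform $g\in G$, $h\in K_a$ and $h'\in K_{a'}$. The owners of its endpoints are $(a,ghK_a)$ and $(a',ghK_{a'})$. They form a random ordered $2$-set of $X$, so the edge is violated with probability at most $\wt(L)\le3\eta$.

\emph{Step 4: few $\fB$-edges are violated.} For $j\in J$, let $R_j$ be the set of vertices $v$ of $X$ such that $f$ violates some edge of $\Phi$ whose endpoints are owned by $b_{j_0}v$ and $b_jv$. Let $R'_j:=R_j\setminus b_j^{-1}D_j$. Let $\sigma\in\mathcal S_j\cap\mathcal S_{j_0}$ and $v\in\sigma\cap R'_j$. The violated edge is inside $\Gamma(\sigma)$, and $f(b_jv)=f_j(b_jv)$. So $P_1(\sigma)$ differs from $f_{j_0}$ at $b_{j_0}v$, or from $f_j$ at $b_jv$. Thus $R'_j(\sigma)\le2\eta$. By~\eqref{eq:sample} we get $\wt(R'_j)\le3\eta$, and hence $\wt(R_j)\le8\eta$.

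A uniform $\fB$-edge of the system $(a,a',J,j_0)$ joins $(b_{j_0}g,{*}0)$ and $(b_jg,{*}1)$, for uniform $g\in G$ and $j\in J$. The owners of its endpoints are $b_{j_0}v$ and $b_jv$, where $v$ is $(a,gK_a)$ or $(a',gK_{a'})$ according to the value of $*$. For uniform $a\ne a'$, the vertex $v$ is a random vertex of $X$, independent of $j$. So the edge is violated with probability at most $8\eta$.

Half of the edges are of each kind. Hence for some $a\ne a'$, the assignment $f$ violates at most an $11\eta/2<\mu$ fraction of the edges of $\Phi(\fA_{a,a'},\fB_{J,j_0})$. This contradicts Theorem~\ref{thm:base}.
\end{proof}

\subsection{Fooling $\Omega(n)$ levels of the SoS hierarchy}\label{sec:xor}

It remains to encode the answers. We use H\aa stad's three-query test~\cite{Has01} with the Hadamard code and without noise, as in~\cite{KhP06}. We may assume that $\eps<1$, and we take the game of Section~\ref{sec:game} with $\theta:=\eps^2$.

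\paragraph{Construction.}
For each $k$-set $\sigma$, fix affine coordinates that identify $\Lambda_\sigma$ with $\F_2^{m_\sigma}$. The answers to an $\ell$-set $\tau$ form a vector space $\F_2^{m_\tau}$. For a seed $\omega$ with questions $\sigma$ and $\tau$, restriction is an affine map $\pi_\omega(y)=M_\omega y+c_\omega$. Let $m=O(1)$ be the largest value of $m_\sigma+m_\tau$. Introduce the variables
\[
U_\sigma(\alpha),\qquad V_\tau(\gamma),\qquad W_{\omega,i}(\alpha)
\qquad\bigl(\alpha\in\F_2^{m_\sigma},\ \gamma\in\F_2^{m_\tau},\ 1\le i\le2^{m-m_\sigma-m_\tau}\bigr).
\]
The instance $\Psi$ has, for all $\omega$, $i$, $\alpha$ and $\gamma$, the equation
\begin{equation}\label{eq:test}
U_\sigma(\alpha)+V_\tau(\gamma)+W_{\omega,i}(\alpha+M_\omega^{\mathsf T}\gamma)=\ip{\gamma,c_\omega}.
\end{equation}
Every seed contributes exactly $2^m$ equations. The three variables of an equation determine $\omega,i,\alpha,\gamma$, so no triple is repeated. There are $O(N)$ variables, and each occurs in $O(1)$ equations.

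\paragraph{Soundness.}
\begin{lemma}\label{lem:sound}
Every assignment satisfies at most a $1/2+\eps$ fraction of the equations of $\Psi$.
\end{lemma}
\begin{proof}
Fix an assignment, and let $\widehat U_\sigma$, $\widehat V_\tau$ and $\widehat W_{\omega,i}$ be the Fourier transforms of the $\pm1$-valued functions $(-1)^{U_\sigma}$, $(-1)^{V_\tau}$ and $(-1)^{W_{\omega,i}}$. For fixed $\omega$ and $i$, the fraction of satisfied equations~\eqref{eq:test} minus the fraction of violated ones is
\[
\sum_y\widehat U_\sigma(y)\,\widehat V_\tau(\pi_\omega(y))\,\widehat W_{\omega,i}(y)
\le\Bigl(\sum_y\widehat U_\sigma(y)^2\,\widehat V_\tau(\pi_\omega(y))^2\Bigr)^{1/2},
\]
where we used Cauchy--Schwarz and Parseval's identity. Let the first prover answer $y$ with probability $\widehat U_\sigma(y)^2$, and let the second prover answer $y'$ with probability $\widehat V_\tau(y')^2$. The sum under the square root is their probability of winning on the seed $\omega$. Its average over $\omega$ is less than $\theta$, by Proposition~\ref{prop:game}. By concavity of the square root, the fraction of satisfied equations is at most $(1+\sqrt\theta)/2\le1/2+\eps$.
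\end{proof}

\paragraph{Completeness.}
\begin{lemma}\label{lem:complete}
Every refutation of $\Psi$ has width $\Omega(N)$.
\end{lemma}
\begin{proof}
Let $K=O(1)$ bound the number of variables of $\Phi$ owned by any set $\Gamma(\sigma)$. Extend the coordinate map $\Lambda_\sigma\to\F_2^{m_\sigma}$ to an affine function $y_\sigma(x)$ of the variables owned by $\Gamma(\sigma)$. Let $x|_\tau$ be the vector of variables owned by $\tau$. Substitute
\[
U_\sigma(\alpha)\mapsto\ip{\alpha,y_\sigma(x)},\qquad
W_{\omega,i}(\alpha)\mapsto\ip{\alpha,y_\sigma(x)},\qquad
V_\tau(\gamma)\mapsto\ip{\gamma,x|_\tau}.
\]
Equation~\eqref{eq:test} becomes $\ip{\gamma,\ x|_\tau+\pi_\omega(y_\sigma(x))}=0$. This equation involves only variables owned by $\Gamma(\sigma)$, and it holds on the non-empty affine space $\Lambda_\sigma$. It is therefore a sum of equations that define $\Lambda_\sigma$, so it is either $0=0$ or derivable from $\Phi$ in width at most $K$. Now apply Lemma~\ref{lem:width}(b) and~\eqref{eq:phiwidth}.
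\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The instance $\Psi$ has at most $CN$ variables, for a constant $C$. Increasing $r$ by one multiplies $N=|\SL_d(\F_{p^r})|$ by a bounded factor. Given $n$, choose the largest $r$ with $CN\le n$, so that $N=\Omega(n)$, and pad $\Psi$ with unused variables.

The field, the group and the complex $X$ can be listed in time polynomial in $N$, by exhaustive search. The $O(1)$ right-hand sides are computed in polynomial time by Theorem~\ref{thm:base}. Everything else is linear algebra in constant dimension, done $O(N)$ times. Lemma~\ref{lem:sound} gives the first item of the theorem, and Lemmas~\ref{lem:complete} and~\ref{lem:sos} give the second.
\end{proof}

{\small
\begin{thebibliography}{DELLM22}

\bibitem[APY09]{APY09} N. Alon, R. Panigrahy and S. Yekhanin. Deterministic approximation algorithms for the nearest codeword problem. In \emph{APPROX-RANDOM}, 2009.

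\bibitem[BLM24]{BLM24} M. Bafna, N. Lifshitz and D. Minzer. Constant degree direct product testers with small soundness. In \emph{FOCS}, 2024. arXiv:2402.00850.

\bibitem[BM24]{BM24} M. Bafna and D. Minzer. Characterizing direct product testing via coboundary expansion. In \emph{STOC}, 2024. arXiv:2308.09668.

\bibitem[BMV25]{BMV25} M. Bafna, D. Minzer and N. Vyas, with an appendix by Z. Yun. Quasi-linear size PCPs with small soundness from HDX. In \emph{STOC}, 2025. arXiv:2407.12762.

\bibitem[BT14]{BT14} V. Bergelson and T. Tao. Multiple recurrence in quasirandom groups. \emph{Geom. Funct. Anal.}, 24, 2014.

\bibitem[BW01]{BW01} E. Ben-Sasson and A. Wigderson. Short proofs are narrow---resolution made simple. \emph{J. ACM}, 48(2), 2001.

\bibitem[Cha16]{Cha16} S. O. Chan. Approximation resistance from pairwise-independent subgroups. \emph{J. ACM}, 63(3), 2016.

\bibitem[DD24]{DD24} Y. Dikstein and I. Dinur. Agreement theorems for high dimensional expanders in the low acceptance regime: the role of covers. In \emph{STOC}, 2024.

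\bibitem[DDL24]{DDL24} Y. Dikstein, I. Dinur and A. Lubotzky. Low acceptance agreement tests via bounded-degree symplectic HDXs. In \emph{FOCS}, 2024. arXiv:2402.01078.

\bibitem[DELLM22]{DELLM22} I. Dinur, S. Evra, R. Livne, A. Lubotzky and S. Mozes. Locally testable codes with constant rate, distance, and locality. In \emph{STOC}, 2022.

\bibitem[DFHT21]{DFHT21} I. Dinur, Y. Filmus, P. Harsha and M. Tulsiani. Explicit SoS lower bounds from high-dimensional expanders. In \emph{ITCS}, 2021. arXiv:2009.05218.

\bibitem[DHLV23]{DHLV23} I. Dinur, M.-H. Hsieh, T.-C. Lin and T. Vidick. Good quantum LDPC codes with linear time decoders. In \emph{STOC}, 2023. arXiv:2206.07750.

\bibitem[DJ02]{DJ02} J. Dymara and T. Januszkiewicz. Cohomology of buildings and their automorphism groups. \emph{Invent. Math.}, 150, 2002.

\bibitem[DM11]{DM11} I. Dinur and O. Meir. Derandomized parallel repetition via structured PCPs. \emph{Comput. Complexity}, 20(2), 2011.

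\bibitem[EJ10]{EJ10} M. Ershov and A. Jaikin-Zapirain. Property (T) for noncommutative universal lattices. \emph{Invent. Math.}, 179, 2010.

\bibitem[GK24]{GK24} L. Golowich and T. Kaufman. NLTS Hamiltonians and strongly-explicit SoS lower bounds from low-rate quantum LDPC codes. In \emph{ITCS}, 2024. arXiv:2311.09503.

\bibitem[Gow08]{Gow08} W. T. Gowers. Quasirandom groups. \emph{Combin. Probab. Comput.}, 17(3), 2008.

\bibitem[Gri01]{Gri01} D. Grigoriev. Linear lower bound on degrees of Positivstellensatz calculus proofs for the parity. \emph{Theoret. Comput. Sci.}, 259, 2001.

\bibitem[H\aa s01]{Has01} J. H\aa stad. Some optimal inapproximability results. \emph{J. ACM}, 48(4), 2001.

\bibitem[HL22]{HL22} M. Hopkins and T.-C. Lin. Explicit lower bounds against $\Omega(n)$-rounds of Sum-of-Squares. In \emph{FOCS}, 2022. arXiv:2204.11469.

\bibitem[IKW12]{IKW12} R. Impagliazzo, V. Kabanets and A. Wigderson. New direct-product testers and 2-query PCPs. \emph{SIAM J. Comput.}, 41(6), 2012.

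\bibitem[KhP06]{KhP06} S. Khot and A. K. Ponnuswami. Better inapproximability results for MaxClique, chromatic number and Min-3Lin-Deletion. In \emph{ICALP}, 2006.

\bibitem[KO23]{KO23} T. Kaufman and I. Oppenheim. High dimensional expanders and coset geometries. \emph{European J. Combin.}, 111, 2023.

\bibitem[KOW25]{KOW25} T. Kaufman, I. Oppenheim and S. Weinberger. Coboundary expansion of coset complexes. In \emph{STOC}, 2025.

\bibitem[KP22]{KP22} G. Kalachev and P. Panteleev. Two-sided robustly testable codes. arXiv:2206.09973, 2022.

\bibitem[LZ22]{LZ22} A. Leverrier and G. Z\'emor. Quantum Tanner codes. In \emph{FOCS}, 2022.

\bibitem[OS25]{OS25} R. O'Donnell and N. G. Singer. Low-soundness direct-product testers and PCPs from Kaufman--Oppenheim complexes. arXiv:2511.10514, 2025.

\bibitem[PK22]{PK22} P. Panteleev and G. Kalachev. Asymptotically good quantum and locally testable classical LDPC codes. In \emph{STOC}, 2022.

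\bibitem[Raz98]{Raz98} R. Raz. A parallel repetition theorem. \emph{SIAM J. Comput.}, 27(3), 1998.

\bibitem[Sch08]{Sch08} G. Schoenebeck. Linear level Lasserre lower bounds for certain $k$-CSPs. In \emph{FOCS}, 2008.

\bibitem[Tul09]{Tul09} M. Tulsiani. CSP gaps and reductions in the Lasserre hierarchy. In \emph{STOC}, 2009.

\end{thebibliography}
}

\appendix

\section{Proof of Lemma~\ref{lem:spectral}}\label{app:spectral}

The argument is the standard one based on angles between subgroups~\cite{DJ02,EJ10,KO23}.

\begin{proof}
Put $\gamma:=p^{-1/2}$. We may assume that $d\gamma\le1/2$, since otherwise $\lambda\ge1$. Let $\rho$ be the representation, let $P_a$ be the orthogonal projection onto the $H_a$-fixed vectors, and let $Q_a:=1-P_a$. For $a\ne b$, let $P_{ab}$ project onto the vectors fixed by both $H_a$ and $H_b$. We first show that
\begin{equation}\label{eq:angle}
\norm{P_aP_b-P_{ab}}\le\gamma .
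\end{equation}
For $x\in H_a$ and $y\in H_b$, the commutator $[x,y]$ is trivial unless $b=a\pm1$, and in that case it is an elementary matrix that commutes with $H_a$ and $H_b$. So it is central in $\ip{H_a,H_b}$, of order $1$ or $p$. It suffices to prove~\eqref{eq:angle} on each irreducible component for this subgroup.

If all these commutators act trivially on the component, then $P_a$ and $P_b$ commute there, and $P_aP_b=P_{ab}$. Otherwise some $[x,y]$ acts as a primitive $p$th root of unity, and $P_{ab}=0$ on the component. Let $v$ and $v'$ be unit vectors in it that are fixed by $H_a$ and $H_b$, respectively. The vectors $\rho(y)^iv$, for $0\le i<p$, are eigenvectors of $\rho(x)$ with distinct eigenvalues, so they are orthonormal. They all have the same inner product with $v'$. Bessel's inequality gives $p\,|\ip{v,v'}|^2\le1$, which proves~\eqref{eq:angle}.

Two facts follow. First, $\norm{P_aP_b-P_bP_a}\le2\gamma$. Second, by Jordan's lemma the space is an orthogonal sum of lines and planes that are invariant under $P_a$ and $P_b$. On a line, $Q_a+Q_b$ acts as $0$, $1$ or $2$. On a plane that does not split further, its eigenvalues are $1\pm c$ with $0\le c\le\gamma$. Hence $(Q_a+Q_b)^2\succeq(1-\gamma)(Q_a+Q_b)$, that is,
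\[
Q_aQ_b+Q_bQ_a\succeq-\gamma(Q_a+Q_b).
\]
Summing over pairs, we see that $L:=\sum_aQ_a$ satisfies $L^2\succeq(1-d\gamma)L\succeq L/2$. The kernel of $L$ is trivial, because the subgroups $H_a$ generate $G$. So $\norm{L^{-1}}\le2$.

Let $M$ be a product of all $d$ projections $P_a$, in any order. Moving $Q_a$ past the factors of $M$ until it meets $P_a$ shows that $\norm{Q_aM}\le2d\gamma$. Therefore $\norm M\le2\norm{LM}\le4d^2\gamma=\lambda$. Finally, $P_au=u$ for $a\notin I$, and $P_au'=u'$ for $a\in I$, since $I$ and $I'$ are disjoint. For $M=\prod_{a\in I}P_a\prod_{a\notin I}P_a$ we get $|\ip{u,u'}|=|\ip{Mu,u'}|\le\lambda\norm u\norm{u'}$.
\end{proof}

\end{document}
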